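\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\FS}{g_{FS}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\X}{\mathcal{X}}

\begin{document}

\title[Ricci flow near the Fubini--Study metric]{The Ricci flow of small perturbations of the Fubini--Study metric in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how Ricci flow leaves the Fubini--Study metric on $\CP^2$. We show that $U(2)$-invariant perturbations in Kr\"oncke's unstable direction form a Type I singularity along a projective line, modeled on the blowdown soliton of Feldman, Ilmanen and Knopf. This behavior had been predicted numerically by Garfinkle, Isenberg, Knopf and Wu. Using a stability theorem of Kim and Ozuch we then remove the symmetry. Every metric near the Fubini--Study metric either shrinks to a point with Fubini--Study limit or forms a blowdown singularity, and the latter happens on an open and dense set.
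\end{abstract}

\tableofcontents

\section{Introduction}
This paper describes the first singularity of every Ricci flow
\begin{equation*}
\partial_t g=-2\Ric
\end{equation*}
that starts close to the Fubini--Study metric $\FS$ on $\CP^2$. We normalize $\Ric(\FS)=6\FS$, so that the unperturbed solution is $(1-12t)\FS$.

Cao, Hamilton and Ilmanen \cite{CHI} found that $\FS$ is neutrally stable at the linear level. Kr\"oncke \cite{Kr} discovered that it is nevertheless dynamically unstable; see also \cite{KS}. These results do not say where the flow goes. Garfinkle, Isenberg, Knopf and Wu \cite{GIKW} simulated $U(2)$-invariant conformal perturbations. Their computations indicate that a local singularity forms, modeled on the shrinking soliton of Feldman, Ilmanen and Knopf \cite{FIK}. The recent account in \cite[Section 1.1]{KO} still records this only as a numerical observation. We prove it, and we show that it is the generic outcome among all small perturbations.

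The setup comes from Appleton's construction of steady solitons on line bundles \cite{A17}. There the metric is described by the sizes $a$ and $b$ of the fiber and the base of the Hopf fibration. A maximum principle for $Q=a/b$ traps the relevant solutions in the region $Q\le1$. A separate computation shows that the Ricci-flat solutions with the given boundary values leave this region. There are analogous steps for the flow. We trap it in a region cut out by $Q\le 1$ and further scale-invariant inequalities, and on this region we find a monotone quantity. A blow-up limit must then be K\"ahler or Einstein, and the Einstein solutions are excluded because they leave the region.

First order inequalities for $U(2)$-invariant flows, including ones that measure the distance from being K\"ahler, appear in \cite{IKS} and \cite{A19}. Our variable $Y$ is used for steady solitons in \cite{Law}. The new ingredients are the second order inequalities of Section \ref{sec:mono} and the resulting monotonicity in time.

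\subsection{Some background on the blowdown soliton}
The \emph{blowdown soliton} \cite{FIK} is a complete $U(2)$-invariant shrinking K\"ahler--Ricci soliton on the line bundle $O(-1)$ over $\CP^1$. A singularity at time $T$ is of \emph{Type I} if $|\Rm|\le C/(T-t)$. Following \cite{KO}, we call it a \emph{blowdown singularity} if every tangent flow there is the blowdown soliton.

Such singularities were found by M\'aximo \cite{M} for K\"ahler flows and by Stolarski \cite{St} for specially constructed initial data; see also \cite{IKS}. Kim and Ozuch recently proved that they are stable.

\begin{thm}[{\cite[corollary following Theorem A]{KO}}]\label{KO}
Let $g(t)$, $t\in[0,T)$, be a Ricci flow on a closed four-manifold $N$ with first singular time $T<\infty$. Suppose there are $t_i\nearrow T$ and $z_i\in N$ such that $(N,(T-t_i)^{-1}g(t_i),z_i)$ converges smoothly to the blowdown soliton and
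\begin{equation}\label{nosecond}
\lim_{R\to\infty}\limsup_{i\to\infty}\;(T-t_i)\sup_{N\setminus B_{g(t_i)}(z_i,R\sqrt{T-t_i})}|\Rm_{g(t_i)}|=0 .
\end{equation}
Then every metric in a $C^{14}$-neighborhood of $g(0)$ develops a blowdown singularity at its first singular time.
\end{thm}

This applies once a flow is known to approach the soliton. Our flows start far from it. In particular, a line in $\CP^2$ has self-intersection $+1$, so the soliton can appear only with the opposite orientation.

\subsection{Perturbations with $U(2)$-symmetry}
Fix a point $o\in\CP^2$, let $\Sigma$ be the projective line at distance $\pi/2$ from $o$, and put
\begin{equation*}
x=\sin^2 d_{\FS}(o,\cdot).
\end{equation*}
Then $x-\frac23$ is a first eigenfunction of the Laplacian, and $-2x\FS$ is, up to scaling, Kr\"oncke's unstable direction. We call a metric or function \emph{symmetric} if it is invariant under all isometries of $\FS$ that fix $o$. These form the group $U(2)$ extended by complex conjugation.

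\begin{thm}[symmetric perturbations]\label{main1}
Let $g(t)$, $t\in[0,T)$, be the maximal Ricci flow on $\CP^2$ starting from one of the following metrics:
\begin{enumerate}
\item $(1+\epsilon x)^{-2}\FS$, for any $\epsilon>0$;
\item $g_\epsilon$ for sufficiently small $\epsilon>0$, where $g_\epsilon$ is any smooth curve of symmetric metrics with $g_0=\FS$ and $\frac{d}{d\epsilon}\big|_{0}g_\epsilon=-2x\FS$, for instance $g_\epsilon=(1-2\epsilon x)\FS$.
\end{enumerate}
Then $T<\infty$ and the singularity is of Type I. As $t\to T$, the metrics $g(t)$ converge smoothly on $\CP^2\setminus\Sigma$, and $(T-t)^{-1}g(t)$, based at any point of $\Sigma$, converges smoothly to the blowdown soliton.
\end{thm}

The proof of this theorem does not use Theorem \ref{KO}.

\subsection{Perturbations without symmetry}
A center manifold argument shows that every flow which leaves $\FS$ follows a single symmetric trajectory. Together with Theorem \ref{KO} this gives our main result.

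\begin{thm}[arbitrary perturbations]\label{main2}
There is a neighborhood $\mathcal U$ of $\FS$ in the space of smooth metrics on $\CP^2$ such that the Ricci flow of each $g\in\mathcal U$ does exactly one of the following at its first singular time $T$:
\begin{enumerate}
\item it shrinks to a point, and $\frac{1}{12(T-t)}g(t)$ converges to $\FS$ modulo diffeomorphisms;
\item it develops a blowdown singularity.
\end{enumerate}
The second alternative holds on an open and dense subset of $\mathcal U$.
\end{thm}

\subsection{An ancient solution and pinched metrics}
The trajectory just mentioned connects the two solitons.

\begin{cor}\label{ancient}
There is a $U(2)$-invariant ancient Ricci flow on $\CP^2$ which converges to $\FS$ as $t\to-\infty$, modulo scaling and diffeomorphisms, and which ends in a singularity as in Theorem \ref{main1}.
\end{cor}

Strictly $\frac14$-pinched metrics become round under Ricci flow \cite{BS}, whereas positive sectional curvature alone is not preserved in dimension four \cite{BK}. Our examples lie just below the pinching threshold.

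\begin{cor}\label{pinched}
For every $\delta<\frac14$ there is a $\delta$-pinched metric on $\CP^2$ along whose Ricci flow the Ricci curvature is unbounded below.
\end{cor}

\section{Symmetric Ricci flow equations}
Away from $\Sigma$ and $o$, a symmetric metric has the form
\begin{equation*}
g=ds^2+a^2\,\sigma\otimes\sigma+b^2\,\pi^*g_{S^2(\frac12)} .
\end{equation*}
Here $s$ is the distance from $\Sigma$, $\pi:S^3\to S^2(\frac12)$ is the Hopf map, and $\sigma$ is the unit one-form dual to its fibers. At $\Sigma$ the function $a$ is odd with $a_s=1$, and $b>0$ is even. At $o$ both are odd, with $a_s=b_s=-1$. Ricci flow preserves this form. Time derivatives are always taken at fixed points of $\CP^2$.

With $Q=a/b$ we define
\begin{equation*}
B=b^2,\qquad G=Q^2,\qquad p=a_s,\qquad Y=\frac{b_s}{Q},\qquad D=\frac{b^2}{a}\,\partial_s ,
\end{equation*}
and we abbreviate
\begin{equation*}
q=p-GY,\qquad r=p-2GY,\qquad V=1-Y^2,\qquad y=-DY,\qquad K=-Dp .
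\end{equation*}
These functions are smooth on $\CP^2$, and all except $B$ are scale-invariant. They satisfy
\begin{equation}\label{Drules}
D\log B=2Y,\qquad DG=2q,\qquad Dq=-K-2qY+Gy .
\end{equation}
We have $D=d/d\xi$, where $\xi=\int_0^s ab^{-2}\,ds$ runs from $0$ at $\Sigma$ to $\infty$ at $o$. The boundary values are
\begin{align*}
\text{on }\Sigma:&\quad G=0,\quad p=q=r=1,\\
\text{at }o:&\quad G=1,\quad p=Y=-1,\quad q=y=K=0 .
\end{align*}
By parity, a smooth symmetric function that vanishes at $o$ is $O(B)$.

Let $e_0=\partial_s$, let $e_1$ be the unit vector along the Hopf fiber, and let $e_2,e_3$ be horizontal. By \cite[Appendix A]{A17}, the sectional curvatures in this frame are
\begin{equation}\label{curv}
\kappa_{01}=\frac KB,\quad \kappa_{02}=\frac{Gy-qY}{B},\quad \kappa_{12}=\frac{G-pY}{B},\quad \kappa_{23}=\frac{4-3G-GY^2}{B},
\end{equation}
with $\kappa_{03}=\kappa_{02}$ and $\kappa_{13}=\kappa_{12}$. The other nonzero components of $\Rm$ are constant multiples of $q/B$.

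The identity $Y\equiv-1$ is the K\"ahler condition for the standard orientation, and $Y\equiv1$ is the K\"ahler condition for the opposite one. For $\FS$ we have
\begin{equation}\label{FSvalues}
B=q=x,\quad G=1-x,\quad Y=-1,\quad r=1,\quad K=4x,\quad D=-2x\frac{d}{dx}.
\end{equation}
We write $\beta(t)$ and $Y_0(t)$ for the values of $B$ and $Y$ on $\Sigma$.

\section{Evolution equations for $Q$, $Y$ and the curvature}
The region that traps the flow is described by four more quantities:
\begin{align*}
W&=3r+4G(1+Y)-3, & E&=V-y,\\
H&=4-3G-GY^2-K, & S&=K+3pY-2GY^2 .
\end{align*}
Two of them measure the traceless Ricci tensor, since by (\ref{curv})
\begin{equation}\label{traceless}
R_{11}-R_{00}=\frac{2GE}{B},\qquad 2R_{22}-R_{00}-R_{11}=\frac{2H}{B}.
\end{equation}
The quantity $S$ is the source term in the equation for $y$. At $o$ we have $W=E=H=0$ and $S=1$.

\begin{lem}\label{evol}
Let $L=B\partial_t-GD^2$ and $Z=4p-2GY$. Along a symmetric Ricci flow, $B[\partial_t,D]=-2HD$ and
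\begin{align}
L\log B&=4pY+4G-8,\label{eB}\\
(L-2GYD)G&=8G(1-G),\label{eG}\\
Lp&=G\big(8GY-2(3+Y^2)p\big),\label{ep}\\
(L-4qD)Y&=VZ,\label{eY}\\
LW&=G\Big(6V+\tfrac83G(1+Y)^2-\tfrac13(26-16Y+6Y^2)W\Big).\label{eW}
\end{align}
Moreover, with $M=L-2rD$,
\begin{align}
(M-4qD)E&=2VH+E\,(2H-2GE-16+14G-6GY^2-20qY),\label{eE}\\
MH&=2G^2E(2V+E)+H\,(8-12G-4GY^2-2H),\label{eH}\\
(M-4qD)y&=4VS+y\,(4Gy+4G-8-2K-24qY),\label{ey}\\
MS&=\Theta+S\,(2S-8-6qY-10GY^2-6Gy),\label{eS}
\end{align}
where
\begin{equation*}
\Theta=6r\big[(4-y)r+(4-3Gy)Y\big]+16GY^2+4G^2y(2V+y).
\end{equation*}
\end{lem}

The computation is given in Appendix A. The equations degenerate at $\Sigma$ and at $o$, so we record the maximum principle that we need. Write $u^-=\max(-u,0)$.

\begin{lem}\label{maxp}
Let $u_1,\dots,u_m$ be smooth symmetric functions on $\CP^2\times[0,T']$ which are nonnegative at $t=0$ and at $o$. Suppose that wherever $u_i<0$,
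\begin{equation*}
(L-\mu_iD)u_i\ge -CB\max_j u_j^- ,
\end{equation*}
where $\mu_i\ge0$ on $\Sigma$. Then all $u_i$ are nonnegative.
\end{lem}
\begin{proof}
Otherwise, for small $\eta>0$, one of the functions $u_i+\eta e^{(C+1)t}$ has a first zero, which is not at $o$. If it lies off $\Sigma$, then $Du_i=0$ and $D^2u_i\ge0$ there. If it lies on $\Sigma$, then $G=0$ and $Du_i=B\partial_s^2u_i\ge0$. In both cases
$$(L-\mu_iD)u_i\le B\partial_tu_i\le-(C+1)B\eta e^{(C+1)t},$$
while $\max_ju_j^-=\eta e^{(C+1)t}$. This is a contradiction.
\end{proof}

A term $cu_i$ on the right hand side is allowed in Lemma \ref{maxp} if $c/B$ is bounded above. This is the case whenever $c$ is smooth and symmetric with $c\le0$ at $o$.

\section{Monotonicity properties of $Y$ and $b$}\label{sec:mono}
We now define the trapping region and show that the flow cannot leave it.

\begin{definition}
A symmetric metric is \emph{admissible} if
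\begin{enumerate}
\item[(A1)] $G\le1$, $|Y|\le1$, $p\le1$ and $W\ge0$;
\item[(A2)] $E\ge0$ and $H\ge0$;
\item[(A3)] $y\ge0$ and $S\ge0$.
\end{enumerate}
\end{definition}

Condition (A2) will make $Y_0$ increase in time, and (A3) will prevent necks. The purpose of $W\ge0$ is the following inequality.

\begin{lem}\label{Theta}
If $0\le G\le1$, $|Y|\le1$, $W\ge0$ and $0\le y\le V$, then $\Theta\ge0$.
\end{lem}
\begin{proof}
The last term of $\Theta$ is nonnegative. We distinguish two cases.

\vspace{0.5em}
\noindent\textbf{Case 1: $G\ge\frac38$.} The quadratic form $6(4-y)r^2+6(4-3Gy)rY+16GY^2$ in $(r,Y)$ is nonnegative if $3(4-3Gy)^2\le32G(4-y)$. This holds because $0<4-3Gy\le4-y\le4$ and $32G\ge12$.

\vspace{0.5em}
\noindent\textbf{Case 2: $G\le\frac38$.} From $W\ge0$ we get
$$r\ge1-\tfrac43G(1+Y)\ge0,\qquad r+Y\ge(1-\tfrac43G)(1+Y).$$
So it suffices to show that the square bracket in $\Theta$ is nonnegative. This is clear if $Y\ge0$. If $Y<0$ we use $y\le V\le2(1+Y)$ to bound the bracket by
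\begin{equation*}
(4-y)(r+Y)+(1-3G)yY\ge\big(3-4G-2\max(1-3G,0)\big)(1+Y)\ge0 .\qedhere
\end{equation*}
\end{proof}

\begin{thm}\label{preserved}
Ricci flow preserves condition (A1). It also preserves admissibility.
\end{thm}
\begin{proof}
We apply Lemma \ref{maxp} repeatedly on a compact time interval. All drift coefficients in Lemma \ref{evol} are nonnegative on $\Sigma$.

Equation (\ref{eG}) gives $1-G\ge0$. By (\ref{eY}),
$$(L-4qD)(1\pm Y)=\pm(1\mp Y)Z\,(1\pm Y).$$
The coefficients on the right equal $-4$ and $0$ at $o$, so $|Y|\le1$. Since $6+2Y^2\ge8|Y|$, equation (\ref{ep}) gives $L(1-p)\ge-2G(3+Y^2)(1-p)$, and hence $p\le1$. Equation (\ref{eW}) gives $W\ge0$. This proves the first statement.

Next consider the pair $(E,H)$. The coefficient of $E$ in (\ref{eE}) and that of $H$ in (\ref{eH}) both equal $-8$ at $o$. The coupling terms are $2VH$ and $2G^2E(2V+E)\ge4G^2VE$, and $0\le V\le CB$. Hence (A2) is preserved. In particular $y\le V$.

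Finally consider $(y,S)$. In (\ref{ey}) the coefficient of $y$ equals $-4$ at $o$, and $4VS\ge-CBS^-$. The set $\{S<0\}$ stays away from $o$, so $B$ is bounded below on it. By Lemma \ref{Theta} we have $\Theta\ge0$ where $y\ge0$. Where $y<0$, we compare with the value of $\Theta$ at $y=0$ and get $\Theta\ge-Cy^-$. Thus (\ref{eS}) satisfies the hypothesis of Lemma \ref{maxp}, and (A3) is preserved.
\end{proof}

\begin{cor}\label{conseq}
An admissible Ricci flow has the following properties, with a universal constant $C$.
\begin{enumerate}
\item $|p|\le1$, $|\Rm|\le C/B$ and $|B_t|\le C$.
\item $Y$ is nonincreasing in $s$. Hence on any interval in $s$ the function $b$ takes its minimum at an endpoint.
\item $\beta'=4Y_0-8\in[-12,-4]$ and $\beta Y_0'=4E|_\Sigma\ge0$.
\item $\partial_t\xi=\int_0^\xi 2HB^{-1}\,d\xi\ge0$.
\item $G\ge\frac35\big(1-e^{-10\xi/3}\big)$.
\end{enumerate}
\end{cor}
\begin{proof}
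The inequality $W\ge0$ gives $p\ge1-2G\ge-1$. From $S\ge0$ and $H\ge0$ we get $-3\le K\le4$, and $0\le y\le1$. Now (1) follows from (\ref{curv}) and $B_t=-2BR_{22}$. Statement (2) is $y\ge0$. For (3), evaluate (\ref{eB}) and (\ref{eY}) on $\Sigma$. Statement (4) is the commutator formula. Finally $W\ge0$ gives $DG=2q\ge2-\frac{10}3G$, which implies (5).
\end{proof}

\section{Formation of a local singularity}\label{sec:local}
In this section and the next, $g(t)$, $t\in[0,T)$, is a maximal Ricci flow with
\begin{equation}\label{hyp}
g(0)\text{ admissible}\qquad\text{and}\qquad Y_0(0)>-1 .
\end{equation}
By Corollary \ref{conseq}, $T$ is finite and $B(\cdot,t)$ converges uniformly to a continuous function $B_T$, with $|B-B_T|\le C(T-t)$. By Shi's local estimates \cite{Shi}, the flow extends smoothly to time $T$ on $\{B_T>0\}$. Our goal is the following theorem.

\begin{thm}\label{local}
We have $\beta(t)\to0$ as $t\to T$, and the singularity is of Type I. There is a closed symmetric ball $\Omega$ around $o$, disjoint from $\Sigma$, on which the curvature stays bounded and on whose boundary $B_T>0$.
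\end{thm}

We first use the monotonicity of $Y_0$ to show that the manifold cannot shrink to a point. We then use the monotonicity of $Y$ in $s$ to control the flow near $o$.

\begin{lem}\label{kahler}
Suppose that $\beta(t)\to0$. Then for each $\Xi>0$ we have $Y\to1$ uniformly on $\{\xi\le\Xi\}$ as $t\to T$.
\end{lem}
\begin{proof}
We have $4(T-t)\le\beta\le12(T-t)$. Let $t_j\to T$ and consider
$$g_j(t)=(T-t_j)^{-1}g\big(T+(T-t_j)t\big),\qquad t\in[-2,-1].$$
Let $U_j(\Xi)$ be the set where $\xi\le\Xi$ at rescaled time $-1$. By Corollary \ref{conseq}(4), $\xi\le\Xi$ holds on this set at earlier times too. Since $|D\log B|\le2$, the rescaled $B$ lies in $[4e^{-2\Xi},24e^{2\Xi}]$ there, so the curvature is bounded.

We have $ds=bQ^{-1}d\xi$. By $Q\le1$ and Corollary \ref{conseq}(5), the width of $U_j(\Xi+1)\setminus U_j(\Xi)$ is bounded below and the radius of $U_j(\Xi)$ is bounded above. Shi's estimates then bound all derivatives of the curvature on $U_j(\Xi)\times[-\frac32,-1]$. We use the normal exponential map of $\Sigma$ at time $-1$ as coordinates, in which $a_{ss}=-\kappa_{01}a$ and $b_{ss}=-\kappa_{02}b$. A subsequence converges smoothly to a symmetric Ricci flow, possibly incomplete, on which $\xi(\cdot,-1)$ takes all values in $[0,\infty)$. The limit satisfies (A1)--(A3).

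Since $Y_0$ is monotone, in the limit it equals a constant $Y_*\in(-1,1]$. Hence $E=0$ on $\Sigma$, by Corollary \ref{conseq}(3). The operator in (\ref{eE}) is
$$M-4qD=B\Big(\partial_t-\partial_s^2-5\frac{a_s}{a}\partial_s+6\frac{b_s}{b}\partial_s\Big).$$
Up to the factor $B$ and a smooth drift, this is the heat operator of the smooth metric $ds^2+a^2g_{S^5}$ on a six-dimensional ball, acting on radial functions. As $VH\ge0$, the strong maximum principle gives $E\equiv0$. Then (\ref{eE}) gives $VH\equiv0$.

The identity $E\equiv0$ is the ODE $DY=-(1-Y^2)$. Suppose that $Y_*<1$. Then $V>0$ everywhere, so $H\equiv0$ and the limit is Einstein. By (\ref{Drules}) we get $Dq=-4(1-G)-2qY$. The function
$$\Psi=4(1-G)-(3-Y)q$$
therefore satisfies
$$D\Psi=-8q+(3-Y)\big(4(1-G)+2qY\big)-qV=(3-Y)\Psi .$$
On $\Sigma$ we have $\Psi=1+Y_*>0$, so $\Psi\ge(1+Y_*)e^{2\xi}$ for all $\xi$. But $|\Psi|\le12$, because $|q|\le2$. This contradiction shows that $Y_*=1$, and the ODE gives $Y\equiv1$. As the sequence $t_j$ was arbitrary, the lemma follows.
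\end{proof}

\begin{lem}\label{notpoint}
The function $B_T$ does not vanish identically.
\end{lem}
\begin{proof}
We may assume that $\beta(t)\to0$. By Lemma \ref{kahler} and $D\log B=2Y$, for each $\Xi$ and all $t$ close to $T$,
\begin{equation}\label{growth}
B\ge4e^{\Xi}(T-t)\quad\text{at }\xi=\Xi .
\end{equation}
For large $\Xi$ this is incompatible with $B\le C(T-t)$.
\end{proof}

Since $B_T(o)=0$, there is a principal orbit at which $B_T>0$ and $b_s<0$ at time $T$. Let $\Omega$ be the closed ball around $o$ that it bounds. By Corollary \ref{conseq}(2), (4) and (5), there are $c>0$ and $t_1<T$ such that
\begin{equation}\label{Omega}
Y\le-c\quad\text{and}\quad G\ge c\qquad\text{on }\Omega\times[t_1,T).
\end{equation}

\begin{lem}\label{nut}
The curvature is bounded on $\Omega\times[0,T)$.
\end{lem}
\begin{proof}
We claim that for some $A,\theta>0$,
\begin{equation}\label{holder}
1-G\le AB^\theta\quad\text{and}\quad1+Y\le AB^\theta\qquad\text{on }\Omega\times[t_1,T).
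\end{equation}
For bounded $\mu$ and $\theta\in(0,1)$, equation (\ref{eB}) gives $(L-\mu D)B^\theta\ge-C\theta B^\theta$. By (\ref{eG}) and (\ref{Omega}),
$$(L-2GYD)(1-G)\le-8c(1-G).$$
Take $\theta$ with $C\theta<8c$. Take $A$ so large that $AB^\theta-(1-G)$ is nonnegative on $\partial\Omega$ and at time $t_1$. This function vanishes at $o$. At a negative minimum it would be a strict supersolution of $L-2GYD$, which is impossible. This proves the first inequality.

We have $DG=2q$, $|Dq|\le9$ and $G\le1$, and $\xi$ ranges up to $\infty$. If $q>0$ at some point, then $G$ increases by at least $q^2/18$ beyond it. Hence $q\le\sqrt{18(1-G)}$. It follows that $Z=4q+2GY\le-c^2$ on the part of $\Omega$ where $B\le B_0$, for some $B_0>0$. There (\ref{eY}) gives
$$(L-4qD)(1+Y)\le-c^2(1+Y).$$
Decrease $\theta$, and increase $A$ so that also $AB_0^\theta\ge2$. The same comparison then proves the second inequality in (\ref{holder}).

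On $\Omega$ we may use $b$ as the radial coordinate:
$$g=\frac{db^2}{GY^2}+b^2\big(G\,\sigma\otimes\sigma+\pi^*g_{S^2(\frac12)}\big).$$
By (\ref{holder}), the ball of radius $r_0$ around $o$ is $(1+O(r_0^{2\theta}))$-bi-Lipschitz to a domain in Euclidean space, uniformly in $t$. The scalar curvature is bounded below. So for small $r_0$, Perelman's pseudolocality theorem \cite[Theorem 10.1]{P} applies on each interval $[t-(\eta r_0)^2,t]\subset[t_1,T)$, with a fixed $\eta>0$. It bounds the curvature at time $t$ within distance $\eta r_0$ of $o$. On the rest of $\Omega$ the function $b$ is bounded below, because $|b_s|\ge c^{3/2}$. There we use $|\Rm|\le C/B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Outside $\Omega$ we have $B\ge\min(\beta,c')$ for some $c'>0$, by Corollary \ref{conseq}(2). Together with Lemma \ref{nut} this gives $|\Rm|\le C+C/\beta$ everywhere. Since the curvature is unbounded as $t\to T$, we must have $\beta\to0$. The Type I bound follows from $\beta\ge4(T-t)$.
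\end{proof}

\section{Asymptotics}
We now identify the singularity.

\begin{thm}\label{asymp}
Assume (\ref{hyp}) and let $z\in\Sigma$. Then, as $t\to T$,
\begin{enumerate}
\item $(\CP^2,(T-t)^{-1}g(t),z)$ converges smoothly to the blowdown soliton;
\item condition (\ref{nosecond}) holds with $z_i=z$ for every sequence $t_i\nearrow T$;
\item $g(t)$ converges smoothly on $\CP^2\setminus\Sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
By the work of Naber \cite{N} and Enders, M\"uller and Topping \cite{EMT}, the rescalings of a Type I flow about a fixed point subconverge to a complete gradient shrinking soliton, $\Ric+\nabla^2f=\frac12g$. By Lemma \ref{kahler} and Corollary \ref{conseq}(3), such a limit is symmetric, with $Y\equiv1$ and $B=4e^{2\xi}$ for $\xi\in[0,\infty)$. After averaging, $f$ is symmetric too.

Since $E=0$, equation (\ref{traceless}) gives $f_{ss}=f_sa_s/a$. Thus $f_s=\frac\gamma2a$ for a constant $\gamma$. By (\ref{curv}), the soliton equation in the direction $e_2$ reads
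$$4-2G-2p+\tfrac\gamma2BG=\tfrac12B.$$
In terms of $\zeta=B/4\in[1,\infty)$ we have $p=G+\zeta G_\zeta$, and the equation becomes
$$\big(\zeta^2e^{-\gamma\zeta}G\big)_\zeta=\zeta(2-\zeta)e^{-\gamma\zeta},\qquad G(1)=0 .$$
If $\gamma\le0$, then $G$ becomes negative. So $\gamma>0$, and the bound $G\le1$ forces
$$0=\int_1^\infty\zeta(2-\zeta)e^{-\gamma\zeta}\,d\zeta=e^{-\gamma}\Big(\frac1\gamma-\frac2{\gamma^3}\Big).$$
Hence $\gamma=\sqrt2$ and
$$G=\frac{(\zeta-1)(\zeta-1+\sqrt2)}{\sqrt2\,\zeta^2}.$$
This is the blowdown soliton \cite{FIK}. The limit does not depend on the subsequence, which proves (1). On its zero section we find
\begin{equation}\label{FIKvalues}
H=2\sqrt2,\qquad R_{00}=\tfrac12(1-\sqrt2)<0 .
\end{equation}

By (\ref{growth}) and Corollary \ref{conseq}(2), for each $\Xi$ and all $t$ close to $T$,
\begin{equation}\label{outer}
B\ge4e^\Xi(T-t)\quad\text{on }\{\xi\ge\Xi\}\setminus\Omega .
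\end{equation}
Hence $(T-t)|\Rm|\le Ce^{-\Xi}+C(T-t)$ on $\{\xi\ge\Xi\}$. The set $\{\xi\le\Xi\}$ lies within distance $C(\Xi)\sqrt{T-t}$ of $z$. This proves (2).

For (3), fix a point $z'\notin\Sigma\cup\Omega$. By (\ref{FIKvalues}) there is a $\xi_0>0$ such that $H\ge1$ and $B\le C(T-t)$ on $\{\xi\le\xi_0\}$ for $t$ close to $T$. Corollary \ref{conseq}(4) gives $\partial_t\xi(z',t)\ge c/(T-t)$ with $c=c(z')>0$, so $\xi(z',t)\to\infty$. By (\ref{outer}), $B(z',t)/(T-t)\to\infty$, and therefore $B_T(z')>0$. Together with Lemma \ref{nut} this proves (3).
\end{proof}

\section{Symmetric perturbations of the Fubini--Study metric}
To prove Theorem \ref{main1} it remains to verify (\ref{hyp}). For the explicit family this is a direct computation.

\begin{lem}\label{explicit}
For every $\epsilon>0$ the metric $(1+\epsilon x)^{-2}\FS$ is admissible and has $Y_0>-1$.
\end{lem}
\begin{proof}
The quantities $G$, $q$ and $D$ are conformally invariant, so they are given by (\ref{FSvalues}). Using $Y=D\log b$ and $p=x+GY$ we find
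$$1+Y=\frac{2\epsilon x}{1+\epsilon x},\qquad y=V,\qquad K=2x(1-Y)+GV.$$
Hence $|Y|\le1$, $p\le1$, and
\begin{equation*}
W=G(1+Y),\qquad E=0,\qquad H=2x(1+Y),\qquad S=1+x(1+Y).\qedhere
\end{equation*}
\end{proof}

Other curves with the same tangent may violate $E\ge0$ at second order in $\epsilon$. The flow repairs this within a fixed time. We allow finite regularity for later use.

\begin{lem}\label{enter}
Let $g_\epsilon$ be a curve of symmetric metrics, of class $C^3$ with values in $C^{20}$. Suppose that $g_0=\FS$ and that $\frac{d}{d\epsilon}\big|_0g_\epsilon$ equals $-2x\FS$ up to a constant multiple of $\FS$ and a Lie derivative of $\FS$. Then there is a $t_1<\frac1{12}$ such that, for small $\epsilon>0$, the Ricci flow of $g_\epsilon$ is admissible at time $t_1$ and there satisfies
$$Y_0=-1+2\epsilon+O(\epsilon^2),\qquad E|_\Sigma\ge\tfrac12\epsilon^2 .$$
\end{lem}
\begin{proof}
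We use the Ricci--DeTurck gauge with background $(1-12t)\FS$. On compact subintervals of $[0,\frac1{12})$ the solution depends smoothly on the initial metric in H\"older norms. The gauge adds to the equations of Lemma \ref{evol} a drift of size $O(\epsilon)$. This does not affect the leading order in $\epsilon$ of a quantity that vanishes for $\epsilon=0$.

For every symmetric metric, $1-G$, $1+Y$ and $y$ are $O(x)$, $1-p$ is $O(1-x)$, and $W$ is $O(x(1-x))$. Also $E$ and $H$ are $O(x^2)$, by (\ref{traceless}), because the Ricci tensor at $o$ is a multiple of the metric. We expand in $\epsilon$ after dividing by these factors.

The functions $1+Y$, $W$, $H$, $E$ are scale-invariant and vanish for $\FS$. Their first variations are therefore unaffected by scaling and by Lie derivatives. By Lemma \ref{explicit}, at $t=0$ these variations are
$$2x,\qquad 2x(1-x),\qquad 4x^2,\qquad 0,$$
respectively. With (\ref{FSvalues}) it follows that $g_\epsilon$ satisfies (A1) for small $\epsilon>0$. By Theorem \ref{preserved}, (A1) continues to hold.

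On the background we have $B=(1-12t)x$, $G=1-x$ and $D=-2x\,d/dx$. The linearizations of (\ref{eY}), (\ref{eH}) and (\ref{eE}) are
\begin{gather*}
(L-4xD)u=(8-12G)u,\qquad (L-2D)u=(8-16G)u,\\
(L-(2+4x)D)u=(4-12G)u .
\end{gather*}
They are solved by $2x$, $4x^2$ and $0$, respectively, and solutions are unique by Lemma \ref{maxp}. Hence on each compact time interval
$$1+Y=2\epsilon x+O(\epsilon^2x),\quad H=4\epsilon x^2+O(\epsilon^2x^2),\quad E=\epsilon^2E_2+O(\epsilon^3x^2).$$
By (\ref{eE}), the coefficient $E_2$ solves
$$(L-(2+4x)D)E_2=32x^3+(4-12G)E_2 .$$
A function $e(t)x^2$ solves this equation exactly when $(1-12t)e'=32-20e$, that is, when
$$e(t)=\tfrac85-A(1-12t)^{5/3}.$$
Choose $A$ so that $E_2\ge e(0)x^2$ at $t=0$. By Lemma \ref{maxp}, $E_2\ge e(t)x^2$ for all $t$. Now fix $t_1$ with $e(t_1)\ge1$. At time $t_1$, for small $\epsilon$, we have
$$E\ge\tfrac12\epsilon^2x^2,\qquad H\ge\epsilon x^2,\qquad y=V-E\ge\epsilon x,\qquad S=1+O(\epsilon).$$
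Thus (A2) and (A3) hold.
\end{proof}

Theorem \ref{main1} now follows from Lemmas \ref{explicit} and \ref{enter} and Theorems \ref{local} and \ref{asymp}. Corollary \ref{pinched} follows from (\ref{FIKvalues}), because $\FS$ is $\frac14$-pinched and $(1+\epsilon x)^{-2}\FS\to\FS$ as $\epsilon\to0$.

\section{Perturbations without symmetry}\label{sec:general}
In this section we prove Theorem \ref{main2}. Center manifolds were first applied to Ricci flow in \cite{GIK}. We work in a slice, so that the center manifold contains no gauge directions.

Fix $k\ge20$ and $\alpha\in(0,1)$. Let $\X_j$ be the closure in $C^{j,\alpha}$ of the smooth symmetric two-tensors $h$ with $\operatorname{div}h=0$ and $\int\operatorname{tr}h=0$. Here and below such operations refer to $\FS$. By Ebin's slice theorem \cite{E}, every smooth metric near $\FS$ can be written as $c\,\psi^*(\FS+h)$, where $c>0$, $\psi$ is a diffeomorphism, and $h\in\X_{k+2}$ is small and depends continuously on the metric.

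For small $h\in\X_{k+2}$ and $g=\FS+h$, there are a unique number $\mu$ and a unique vector field $X$ orthogonal to the Killing fields such that
$$F(h):=-2\Ric(g)+\mu g+\mathcal L_Xg\in\X_k .$$
Indeed, the linear elliptic system for $(\mu,X)$ is invertible at $h=0$. The map $F$ is smooth and commutes with the isometries of $\FS$, and $F(0)=0$ with $\mu=12$. A solution of
\begin{equation}\label{slice}
\partial_\tau h=F(h)
\end{equation}
gives a Ricci flow $c(\tau)\psi_\tau^*(\FS+h(\tau))$, where $c'=-\mu c$, $dt=c\,d\tau$, and $\psi_\tau$ is generated by $-X$.

The linearization of $F$ at $0$ is $A=\Delta+2\Rm$. This is because $A$ preserves both constraints and differs from $-2\Ric'+12$ by a Lie derivative. The slice splits into the transverse traceless tensors and the span of the tensors
$$(\lambda-6)\varphi\,\FS+\nabla^2\varphi,\qquad-\Delta\varphi=\lambda\varphi,\quad\lambda\in\{12,32,\dots\}.$$
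On the former $A$ is negative definite \cite{Ko}, and on the latter it acts by $12-\lambda$. So $A\le0$, and its kernel corresponds to the first eigenfunctions. We identify $\ker A$ with the traceless Hermitian $3\times3$ matrices $v$ through
$$v\mapsto\varphi_v\FS+\tfrac16\nabla^2\varphi_v,\qquad\varphi_v([z])=\langle vz,z\rangle/|z|^2 .$$

Theorem \ref{CM} in Appendix B provides an equivariant center manifold $\{v+\Gamma(v)\}$, on which (\ref{slice}) reduces to an equivariant ODE $v'=f(v)$. Up to a factor there is only one $SU(3)$-equivariant quadratic map on $\ker A$, so
$$f(v)=\kappa\big(v^2-\tfrac13\operatorname{tr}(v^2)I\big)+O(|v|^3).$$
Take $o=[1:0:0]$ and consider the ray
$$v_\epsilon=\epsilon\operatorname{diag}\big(\tfrac43,-\tfrac23,-\tfrac23\big),\qquad g_\epsilon=\FS+v_\epsilon+\Gamma(v_\epsilon).$$

\begin{lem}\label{ray}
We have $\kappa>0$. For small $\epsilon>0$ the Ricci flow of $g_\epsilon$ satisfies the conclusions of Theorems \ref{local} and \ref{asymp}.
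\end{lem}
\begin{proof}
By equivariance the metrics $g_\epsilon$ are symmetric and the ray is invariant, with $\epsilon'=\frac23\kappa\epsilon^2+O(\epsilon^3)$. Since $\varphi_{v_\epsilon}=\epsilon(\frac43-2x)$, Lemma \ref{enter} applies to the curve $g_\epsilon$. This gives the second statement.

The number $Y_0$ is unchanged by scaling and by equivariant diffeomorphisms. Along the ray it is a $C^3$ function of $\epsilon$ with derivative $2$ at $0$. Hence $dY_0/d\tau=\frac43\kappa\epsilon^2+O(\epsilon^3)$ on bounded time intervals. By Lemma \ref{enter} and Corollary \ref{conseq}(3), this derivative is at least $c\epsilon^2$ at the time corresponding to $t_1$. So $\kappa>0$.
\end{proof}

Let $v_1\ge v_2\ge v_3$ be the eigenvalues of $v$, and put $d_1=v_1-v_2$ and $d_2=v_2-v_3$.

\begin{lem}\label{ode}
Near $v=0$, solutions of $v'=f(v)$ keep their eigenspaces, and
$$d_1'\ge c\,d_1^2,\qquad d_2'\le-c\,d_2^2$$
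for some $c>0$. The sets $\{d_1=0\}$ and $\{d_2=0\}$ are invariant.
\end{lem}
\begin{proof}
By equivariance, $f$ maps diagonal matrices to diagonal matrices, and on these $f_i-f_j$ vanishes where $v_i=v_j$. As $f$ is $C^3$ and $v$ is traceless,
$$d_1'=d_1\big(-\kappa v_3+O(|v|^2)\big),\qquad d_2'=d_2\big(-\kappa v_1+O(|v|^2)\big).$$
The lemma follows from $-v_3=\frac13(d_1+2d_2)$ and $v_1=\frac13(2d_1+d_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $\epsilon_1>0$ so small that Lemma \ref{ray} applies to $g_{\epsilon_1}$. We also require that on $\{d_1,d_2\le4\epsilon_1\}$ Lemma \ref{ode} holds and the cutoff in Theorem \ref{CM} is inactive. We apply Theorem \ref{KO} to the flow of $g_{\epsilon_1}$, after a short time of Ricci--DeTurck flow which makes all nearby metrics smooth. This gives a $C^{k+2,\alpha}$-neighborhood $\mathcal V$ of $g_{\epsilon_1}$ in which every metric develops a blowdown singularity.

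Let $h_0\in\X_{k+2}$ be small, and let $h(\tau)$ and $\bar v(\tau)$ be as in Theorem \ref{CM}(2). Then $|\bar v(0)|\le C\|h_0\|$. As long as $d_1(\bar v),d_2(\bar v)\le2\epsilon_1$, the function $h$ solves (\ref{slice}).

\vspace{0.5em}
\noindent\textbf{Case 1: $d_1(\bar v(0))=0$.} By Lemma \ref{ode}, $d_1$ stays zero and $d_2$ decreases to zero. So $h(\tau)$ solves (\ref{slice}) for all $\tau$ and tends to $0$, and $\mu\to12$. Then $T=\int_0^\infty c\,d\tau$ is finite and $c\sim12(T-t)$. This is the first alternative.

\vspace{0.5em}
\noindent\textbf{Case 2: $d_1(\bar v(0))>0$.} By Lemma \ref{ode}, $d_1$ reaches $2\epsilon_1$ at a finite time $\tau_1$, while $d_2\le C\|h_0\|$ throughout. Up to an isometry of $\FS$, the metric $\FS+h(\tau_1)$ is therefore within $C\|h_0\|$ of $g_{\epsilon_1}$. If $h_0$ is small enough it lies in $\mathcal V$, and the second alternative holds.

\vspace{0.5em}
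The alternatives exclude each other, as the blowdown soliton is noncompact. By Lemma \ref{phase}, $\bar v(0)$ depends continuously on $h_0$, so Case 2 is an open condition. By the same lemma and invariance of domain, the map $v\mapsto\bar v(0)$ associated with the initial data $h_0+v$ is open on a neighborhood of $0$ in $\ker A$. The set $\{d_1=0\}$ has empty interior. Hence there are arbitrarily small $v\in\ker A$ for which $h_0+v$ falls under Case 2. These perturbations are smooth, which proves density.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ancient}]
Since $\kappa>0$, the solution through $g_{\epsilon_1}$ exists on the ray for all $\tau\le0$ and tends to $\FS$ as $\tau\to-\infty$. Because $\mu\to12$, we have $c\to\infty$ and $t\to-\infty$. The corresponding Ricci flow is therefore ancient, and its future is described by Lemma \ref{ray}.
\end{proof}

\section{Conjectures}
We close with two statements that we have not proved. Kr\"oncke's instability occurs in every complex dimension $n\ge2$, but Lemma \ref{Theta} depends on the constants of real dimension four.

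\begin{conj}
Theorem \ref{main1} holds on $\CP^n$ for all $n\ge2$, with $\Sigma$ a hyperplane and with the shrinking soliton of \cite{FIK} on $O(-1)\to\CP^{n-1}$ as the model.
\end{conj}

According to \cite[Theorem B]{KO}, the flows of Theorem \ref{main1} can be continued by blowing down $\Sigma$, which turns $\CP^2$ into $S^4$.

\begin{conj}
The continuation of the ancient solution of Corollary \ref{ancient} has no further singularity until it shrinks to a round point.
\end{conj}

\section*{Appendix A}
This appendix contains the proof of Lemma \ref{evol}. By (\ref{curv}),
$$BR_{11}=K+2G-2pY,\qquad BR_{22}=Gy-2pY+4-2G.$$
Under Ricci flow $\partial_t\log a=-R_{11}$, $\partial_t\log b=-R_{22}$ and $[\partial_t,\partial_s]=R_{00}\partial_s$. With (\ref{traceless}) this gives $B[\partial_t,D]=-2HD$. With (\ref{Drules}) it also gives (\ref{eB}) and
$$LG=4GqY+8G(1-G),$$
which is (\ref{eG}). Differentiating $a_t=a_{ss}+2a_sb_s/b-2a^3/b^4$ in $s$ yields
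$$p_t=p_{ss}+\Big(\frac{2b_s}{b}-\frac{a_s}{a}\Big)p_s+\frac{G\Lambda}{B},$$
where
$$\Lambda=8GY-2(3+Y^2)p=2GYV-2(3+Y^2)q .$$
Since $B\partial_s^2=GD^2+rD$, this is (\ref{ep}).

We use two general rules. The first follows from the commutator formula, and the second holds for $L$ with any drift:
$$M(Du)=-2H\,Du+(D-2Y)Lu,\qquad M(uw)=u\,Mw+w\,Mu-2G\,Du\,Dw .$$
The first rule with $u=\frac12\log B$ gives $MY=VZ-2py$, which is (\ref{eY}). Consequently
$$L(GY)=G\big(4q+2GYV+8Y(1-G)\big).$$
Since $W=3p-2GY+4G-3$, we obtain
$$LW=G\big(2GYV-(26-16Y+6Y^2)q+(32-16Y)(1-G)\big).$$
Substituting $q=\frac13W+1-G-\frac13G(1+Y)$ gives (\ref{eW}).

Next apply the first rule to $u=Y$, with $LY=VZ-4qy$, $DV=2Yy$ and $DZ=-4K-4qY+2Gy$. This gives (\ref{ey}). We also have
$$(M-4qD)V=-2Y(VZ+2ry)+2Gy^2.$$
Subtract (\ref{ey}) from this and substitute $y=V-E$, $K=4-3G-GY^2-H$ and $S=4-3G+3qY-H$. The terms containing neither $E$ nor $H$ cancel, and (\ref{eE}) remains.

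For the last two equations we compute
\begin{align*}
MG&=8GqY-4q^2+8G(1-G),\\
MK&=2K(K-4)+4Gy(2G-pY)-16GqY-2r\Lambda,\\
M(pY)&=GY\Lambda+2rYK+pVZ-2p^2y-2GKy,\\
M(GY^2)&=Y^2MG+2GYVZ+4GY(2q-p)y-2G^2y^2 .
\end{align*}
Put $N=4-3G-GY^2$. Then
$$MH=2K(4-K)+2G^2y^2-8G^2Vy+P_1,$$
where
$$P_1=-(3+Y^2)MG-2GYVZ+16GqY+2r\Lambda=6G^2V^2-2N(4-N).$$
Substituting $K=N-H$ and $y=V-E$ gives (\ref{eH}). Similarly,
$$MS=2K^2+K(6rY-8-6Gy)+y\,(8G^2-6p^2+4GpY-16GqY)+4G^2y^2+P_2,$$
where
\begin{align*}
P_2&=-16GqY+(3GY-2r)\Lambda+(3p-4GY)VZ-2Y^2MG\\
&=24q^2-24GqY(2+Y^2)+8G^2Y^2(3-Y^2)-16GY^2 .
\end{align*}
Substitute $K=S-J$ with $J=3qY+GY^2$. The terms containing $S$ are those in (\ref{eS}). The remaining ones add up to $\Theta$, because
\begin{align*}
2J^2-J(6rY-8)+P_2&=24r^2+24rY+16GY^2,\\
8G^2-6p^2+4GpY-16GqY+6GJ&=8G^2V-6r^2-18GrY .
\end{align*}

\section*{Appendix B}
Here we state the center manifold theorem used in Section \ref{sec:general}. Let $F$ be a smooth map from a neighborhood of $0$ in $\X_{k+2}$ to $\X_k$, with $F(0)=0$. Suppose that $A=dF(0)$ generates an analytic semigroup, that $0$ is a semisimple eigenvalue of finite multiplicity with spectral projection $P$, and that the rest of the spectrum lies in $\{\operatorname{Re}<-2\omega\}$ for some $\omega>0$. All of this holds in Section \ref{sec:general}, where $A$ is the restriction of a self-adjoint elliptic operator to an invariant subspace.

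Write $h=v+w$ with $v=Ph$. Let $\chi$ be a radial cutoff function on $\ker A$ which equals $1$ on the unit ball. For $\rho>0$ consider the modified equation
$$\partial_\tau h=Ah+(F-A)\big(\chi(v/\rho)v+w\big).$$
It agrees with (\ref{slice}) while $|v|\le\rho$.

\begin{thm}[{Da Prato and Lunardi \cite{DL}, \cite[Section 9.2]{Lu}}]\label{CM}
For small $\rho$ the following hold.
\begin{enumerate}
\item There is a $C^4$ map $\Gamma:\ker A\to\ker P\cap\X_{k+2}$, with $\Gamma(0)=0$ and $d\Gamma(0)=0$, whose graph is invariant under the modified equation. On the graph the equation reduces to an ODE $v'=f(v)$, where $f$ has Lipschitz constant at most $\omega/2$.
\item For small $h_0\in\X_{k+2}$ the solution $h(\tau)$ of the modified equation exists for all $\tau\ge0$, and there is a solution $\bar v$ of the ODE with
$$\|h(\tau)-\bar v(\tau)-\Gamma(\bar v(\tau))\|_{\X_{k+2}}\le Ce^{-\omega\tau}\|h_0\|_{\X_{k+2}} .$$
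\end{enumerate}
\end{thm}

The map $\Gamma$ is the unique fixed point of a contraction built from the modified equation. It therefore commutes with the isometries of $\FS$. We also need the following standard complement.

\begin{lem}\label{phase}
For small $\rho$, the map $h_0\mapsto\bar v(0)$ is continuous, and it is injective on each set on which $(I-P)h_0$ is constant.
\end{lem}
\begin{proof}
Let $\phi_\tau$ be the flow of $f$. Then $|\phi_{-\tau}(Ph(\tau))-\bar v(0)|\le Ce^{-\omega\tau/2}\|h_0\|$. So the map is a uniform limit of continuous maps.

Let $u$ be the difference of two solutions with the same $(I-P)h_0$ and the same $\bar v(0)$. Then $m=\sup_\tau e^{\omega\tau}\|u(\tau)\|_{\X_{k+2}}$ is finite. We have $u'=Au+n$ with $\|n\|_{\X_k}\le\eta\|u\|_{\X_{k+2}}$, where $\eta\to0$ as $\rho\to0$. Therefore
$$u(\tau)=\int_0^\tau e^{(\tau-\tau')A}(I-P)n(\tau')\,d\tau'-\int_\tau^\infty Pn(\tau')\,d\tau' .$$
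Maximal regularity in little H\"older spaces \cite{Lu} gives $m\le C\eta m$. Hence $u=0$ when $\rho$ is small.
\end{proof}

\end{document}
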